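# A theta correspondence for $F_4\times \mathrm{PGSp}_8$ from $L^2$-models of minimal representations

Claude

*Autonomous unpublished manuscript*

**Abstract.** Over any local field of characteristic zero, we construct a unitary representation of $F_4\times\mathrm{PGSp}_8$ on the $L^2$-space of a $44$-dimensional variety. It is a direct integral of minimal representations of groups of type $E_7$, defined over the discriminant algebras of quaternary quadratic forms. Generators of both groups act by explicit formulas.

Over $\mathbb R$ and $\mathbb C$, both enveloping algebras act faithfully by differential operators. Their infinitesimal characters correspond exactly as predicted by endoscopic transfer along $\mathrm{Spin}_9\subset F_4$. This gives a theta correspondence of equal rank for $F_4$, although $F_4\times \mathrm{Sp}_8$ lies in no exceptional group.

## Introduction

The classical theta correspondence arises by restricting the Weil representation to a dual pair in a symplectic group [How89]. Replacing the Weil representation by the minimal representation of an exceptional group gives exceptional theta correspondences [HPS96, MS97]. These are now well developed. Howe duality is known for the main $p$-adic pairs involving $G_2$ [GS23], and there are recent results for $\mathrm{SL}_3$-pairs [BGS26] and for real groups [FL26, LS26, Sav26].

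Explicit realizations are a basic tool in this theory. Kazhdan and Savin [KS90] constructed $L^2$-models attached to the Heisenberg parabolic subgroup of a split group. Frahm [Fra22] derived these models uniformly over $\mathbb R$, extended them to the quaternionic groups, and suggested that they might lead to a wider and more explicit theta correspondence.

The supply of exceptional dual pairs is limited, because the ambient group is at most $E_8$. The partners of $F_4$ are forms of $\mathbb Z/2$, $\mathrm{PGL}_2$ and $G_2$. Their lifts to $F_4$ have infinitesimal characters depending on at most two parameters out of four [HPS96, Li99], so most of the tempered spectrum of $F_4$ is out of reach. Langlands functoriality suggests a larger partner, the endoscopic group $\mathrm{PGSp}_8$. Its dual group $\mathrm{Spin}_9$ has full rank in $F_4$.

In this paper we construct a theta kernel for that pair, without an ambient group. A quadratic form $h$ in four variables determines a quaternion algebra over its discriminant algebra. This in turn determines a group of type $E_7$ containing $F_4$. We integrate the minimal representations of these groups over $h$. The group $F_4$ and the Siegel parabolic subgroup of $\mathrm{Sp}_8$ act on the result by construction. The main theorem states that the second action extends to $\mathrm{PGSp}_8$.

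Several earlier ideas enter.

- Extending a representation from a parabolic subgroup by checking rank two relations is the method of [KS90].
- Dvorsky and Sahi [DS98] obtained correspondences without an ambient group from tensor products of singular representations. Their second group is a stabilizer inside a Levi subgroup of the first.
- The coordinates in Section 3 are a group-level counterpart of the free field realization of rank two instanton vertex algebras by Beem, Meneghelli, Peelaers and Rastelli [BMPR19].
- Section 5 is an infinitesimal version of the Jacquet module computations in [Kud86, MS97].

Global constructions for $F_4$ of a different kind, based on Fourier coefficients, are studied in [GH13].

## 1. Statement of the results

Let $F$ be a local field of characteristic zero with a non-trivial additive character $\psi$. Let $G$ be the split group of type $F_4$ over $F$ and let $H=\mathrm{Sp}_8(F)$. The Siegel parabolic subgroup $Q\subset H$ is generated by
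$$\mathbf m(k)=\begin{pmatrix}k^{-t}&0\\0&k\end{pmatrix},\qquad \mathbf n(b)=\begin{pmatrix}1&b\\0&1\end{pmatrix}\qquad(k\in \mathrm{GL}_4(F),\ b\in\mathrm{Sym}_4(F)).$$

### 1.1 The representation

Let $B$ be a quaternion algebra. The minimal representation of the group of type $E_7$ attached to $J=\mathrm{Herm}_3(B)$ is realized on $L^2(F\times F\times J)$. We write $\Pi_B$ for its restriction to $G$; see Section 2.2.

For a non-degenerate $h\in\mathrm{Sym}_4(F)$, consider the Clifford algebra with relations $e_ie_j+e_je_i=2h_{ij}$. Its even part $B_h$ is a quaternion algebra over
$$K_h=F[z],\qquad z=e_1\wedge e_2\wedge e_3\wedge e_4,\qquad z^2=\det h .$$
Using the character $\psi\circ\mathrm{Tr}_{K_h/F}$ we obtain a representation $\Pi_{B_h}$ of $F_4(K_h)$, which we restrict to $G$. If $K_h=F\times F$, it is a tensor product of two representations. Put
$$X=\{(h,\boldsymbol\lambda,\mathbf a,\boldsymbol\xi):\ \boldsymbol\lambda,\mathbf a\in K_h,\ \boldsymbol\xi\in\mathrm{Herm}_3(B_h)\},\qquad L^2(X)=\int^\oplus\Pi_{B_h}\,dh .$$
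Then $\dim X=10+2\cdot17=44$. A change of basis $e\mapsto ke$ identifies $B_h$ with $B_{khk^t}$. This defines an action of $\mathrm{GL}_4(F)$ on $X$, and the induced action on $L^2(X)$ commutes with $G$.

**Theorem A** (see Section 4). *There is a unitary representation $\Omega$ of $G\times\mathrm{PGSp}_8(F)$ on $L^2(X)$ with the following properties:*

1. *$G$ acts on each fibre by $\Pi_{B_h}$;*
2. *$\mathbf m(k)$ acts by change of basis;*
3. *$\mathbf n(b)$ acts by multiplication by $\psi(\operatorname{tr}bh)$.*

*The remaining generators of $H$ act by formula (4.1).*

### 1.2 The Lie algebra action and functoriality

Realize the root system of $F_4$ as the union of the root system $\{\pm2\varepsilon_i,\pm\varepsilon_i\pm\varepsilon_j\}$ of $\mathrm{Sp}_8$ and the set $\{\pm\varepsilon_1\pm\varepsilon_2\pm\varepsilon_3\pm\varepsilon_4\}$. Then $W(C_4)\subset W(F_4)$. The Harish-Chandra isomorphisms therefore give an embedding of the centers of the enveloping algebras,
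$$Z(\mathfrak g)\to Z(\mathfrak h),\qquad \mathsf z\mapsto\mathsf z^H .$$
This is the map attached to $\mathrm{Spin}_9\subset F_4$ by functoriality.

**Theorem B** (see Section 5). *Let $F=\mathbb R$ or $\mathbb C$. Then $\mathfrak g\oplus\mathfrak h$ acts in $\Omega$ by differential operators with rational coefficients, and*
$$d\Omega(\mathsf z)=d\Omega(\mathsf z^H)\qquad\text{for all }\mathsf z\in Z(\mathfrak g).$$
*Moreover, $d\Omega$ is injective on $U(\mathfrak g)$ and on $U(\mathfrak h)$.*

The number of variables is the one expected for a correspondence of equal rank. Indeed $44=24+16+4$ is the sum of the maximal Gelfand–Kirillov dimensions for $G$ and $H$ and their common rank.

### 1.3 The correspondence

Both groups are of type I, so we can write
$$\Omega\simeq\int_{\widehat G}^\oplus\pi\boxtimes\theta(\pi)\,d\mu(\pi)$$
with unitary representations $\theta(\pi)$ of $\mathrm{PGSp}_8(F)$. Mackey theory applied to $\theta(\pi)|_Q$ attaches to each non-degenerate $h$ a unitary representation $\theta(\pi)_h$ of $\mathrm O(h)$. This is the $L^2$-version of the $h$-th Fourier coefficient.

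**Corollary C.** *For every non-degenerate $h$,*
$$\Pi_{B_h}|_{G\times \mathrm O(h)}\simeq\int_{\widehat G}^\oplus\pi\boxtimes\theta(\pi)_h\,d\mu(\pi).$$
*If $F=\mathbb R$ or $\mathbb C$, then almost every irreducible constituent $\pi\boxtimes\pi'$ of $\Omega$ has matching infinitesimal characters. In particular, outside a null set, each $\pi$ is paired with finitely many $\pi'$ and conversely.*

When $\det h$ is a square, the left hand side is the restriction to $F_4$ of the tensor square of a minimal representation of $E_7$.

### 1.4 Outlook

We do not prove that $\theta(\pi)$ is irreducible. We also do not match non-archimedean Langlands parameters or construct an automorphic realization of $\Omega$. Theorem A suggests that the last should be a Siegel modular form of genus four whose Fourier coefficients are $E_7$ theta functions over quadratic algebras.

## 2. Weil representations and the Heisenberg $L^2$-model

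All $L^2$-spaces consist of half-densities. A birational map $\phi$ therefore induces a unitary push-forward operator $[\phi]$. Functions also denote multiplication operators. Fourier integrals are made unitary by a positive factor, and null sets are ignored.

We use the Curtis–Tits theorem [Cur65, Tit74] in the following form. The group of $F$-points of a split simply connected simple group is the amalgam of the subgroups generated by pairs of simple root $\mathrm{SL}_2$'s. A unitary representation obtained in this way is continuous if its restrictions to these $\mathrm{SL}_2$'s are, as one sees on the big Bruhat cell.

### 2.1 Two representations of $\mathrm{SL}_2$

Let $u(t)=\left(\begin{smallmatrix}1&t\\0&1\end{smallmatrix}\right)$ and let $\bar u(t)$ be its transpose. Write $g\mapsto g^c$ for the automorphism with $u(t)^c=u(t/c)$ and $\bar u(t)^c=\bar u(ct)$.

Let $(U,q)$ be a non-degenerate quadratic space and put $(x,w)=q(x+w)-q(x)-q(w)$. In the Weil representation $\omega_q$ of $\mathrm{Mp}_2(F)$ on $L^2(U)$:

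- $u(t)$ acts by $\psi(tq(x))$;
- $\bar u(t)$ multiplies the character $x\mapsto\psi((x,w))$ by $\psi(-tq(w))$;
- a lift of $\mathrm{diag}(c^{-1},c)$ acts by $\chi_q(c)[x\mapsto cx]$, where $\chi_q(c)$ is a root of unity.

If $\dim U$ is even, then $\omega_q$ factors through $\mathrm{SL}_2(F)$ and $\chi_q$ is the discriminant character.

Let $\rho_c$ be the representation induced from the character $\bar u(t)\mapsto\psi(ct)$. Using the section $s(\mu,a)=u(\mu/a)\,\mathrm{diag}(a^{-1},a)$, it acts on functions of $(\mu,a)\in F^2$ by
$$\rho_c(u(t))=[\mu\mapsto\mu+ta],\qquad \rho_c(\bar u(t))=[a\mapsto a+t\mu]\;\psi\Big(\frac{ct}{a(a+t\mu)}\Big).\tag{2.1}$$
Diagonal matrices act by push-forward. The transform $f\mapsto\int f\,\psi(m\mu/a)\,d\mu$ gives the *$m$-picture* of $\rho_c$, in which $u(t)$ acts by $\psi(tm)$. Checking on $u$ and $\bar u$ gives
$$\omega_q(g^c)=\omega_{q/c}(g),\qquad [m\mapsto m/c]\,\rho_e(g^c)\,[m\mapsto cm]=\rho_{ce}(g).\tag{2.2}$$

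**Lemma 2.1.** *Consider $\omega_q\otimes\rho_c$ in the $m$-picture, and use $\lambda=m+q(x)$ as a coordinate in place of $m$. Write*
$$f(\lambda,a,x)=\chi_q(a)\iint\check f(\mu,a,w)\,\psi\Big(\frac{\lambda\mu+(x,w)}{a}\Big)\,d\mu\,dw .$$
*Then the action on $\check f$ commutes with all bounded functions of $w$. If $\dim U$ is even, it equals $\int^\oplus\rho_{c-q(w)}\,dw$.*

*Proof.* Return to the variables $(\mu,a)$. The operator
$$\omega_q(s(\mu,a))=\chi_q(a)\,\psi(\mu q(x)/a)\,[x\mapsto ax]$$
intertwines the representation induced from $\bar u(t)\mapsto\psi(ct)\,\omega_q(\bar u(t))$ with $\omega_q\otimes\rho_c$. Now expand in the characters $\psi((x,w))$, which diagonalize $\omega_q(\bar u(t))$. ∎

### 2.2 The model

Let $N\subset G$ be the unipotent radical of the Heisenberg parabolic subgroup, and let $M=\mathrm{Sp}_6(F)$ be the derived group of its Levi factor. Let $\beta$ be the simple root not belonging to $M$. Then $G$ is generated by $M$ and $\mathrm{SL}_2^\beta$.

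Let $n$ and $\langle\,,\rangle$ be the norm and the trace form of $J=\mathrm{Herm}_3(B)$. On functions of $(\lambda,a,\xi)\in F\times F\times J$ we have the *Heisenberg operators*
$$\psi(t\lambda),\qquad\psi(ta+\langle v,\xi\rangle),\qquad[(a,\xi)\mapsto(a+\lambda t,\xi+\lambda v)]\qquad(t\in F,\ v\in J).$$
Put $\Phi=\psi(n(\xi)/\lambda a)$.

**Theorem 2.2** ([KS90, Rum97, Fra22]). *There is a unitary representation $\Pi_B$ of $G$ on $L^2(F\times F\times J)$ with the following properties.*

1. *$N$ acts by the Heisenberg operators with $v\in\mathrm{Sym}_3(F)$.*
2. *$M$ commutes with functions of $\lambda$ and normalizes the group of Heisenberg operators. Its subgroup $\mathrm{SL}_3(F)$ acts by $[\xi\mapsto g\xi g^t]$. Its $i$-th long root $\mathrm{SL}_2$ acts linearly on the column $(\xi_{ii},a)$ and by $\omega_{-\det/\lambda}$ on the complementary block $\xi'\in\mathrm{Herm}_2(B)$.*
3. *$\mathrm{SL}_2^\beta$ acts on the column $(a,\lambda)$ by $\rho_{n(\xi)}$. That is, its root subgroups act by*
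$$x_\beta(t)=[a\mapsto a+t\lambda],\qquad x_{-\beta}(t)=\Phi^{-1}\,[\lambda\mapsto\lambda+ta]\,\Phi .$$

Since signs matter below, we recall why this normalization is correct. Item (2) describes the Weil representation of $M$ on the Freudenthal module $F\oplus J\oplus J\oplus F$. By the Curtis–Tits theorem, the only non-obvious relation is the one between $\mathrm{SL}_2^\beta$ and the first long root $\mathrm{SL}_2$.

Write $n(\xi)=\xi_{11}\det\xi'+\varphi$. For fixed $\xi_{12},\xi_{13}$, the term $\varphi$ is an isotropic linear form in $\xi'$. Hence $\omega_{-\det}$ and $\psi(t\varphi)$ generate a representation of the stabilizer $\mathrm{SL}_2\ltimes F^2$ of the first basis vector in $\mathrm{SL}_3$. Here $1+tE_{32}$ acts by $\psi(-t\det\xi')$ and $1+tE_{12}$ acts by $\psi(t\varphi)$. Induce this representation to $\mathrm{SL}_3$, using the section with columns $(\lambda,a,\xi_{11})$, $(0,\lambda^{-1},0)$ and $(0,0,1)$. The two simple root $\mathrm{SL}_2$'s then act exactly as in (2) and (3).

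Let $\iota$ denote the action of the $\mathrm{SL}_2$ of the highest root, normalized by $\iota(u(t))=\psi(t\lambda)$. It commutes with $M$.

**Lemma 2.3.** *Write $\Phi f=\int\tilde f(\lambda,a,Z)\,\psi(-\langle\xi,Z\rangle/a)\,dZ$. Then $\iota$ acts on $\tilde f$ by $\int^\oplus\rho_{n(Z)}\,dZ$ in the $m$-picture, with $m=\lambda$. In particular,*
$$\iota(\mathrm{diag}(c^{-1},c))=[(\lambda,a,\xi)\mapsto(c^2\lambda,ca,c\xi)].\tag{2.3}$$

*Proof.* We use the two Weyl group representatives $\mathsf A$ and $\mathsf S$ of [KS90]; see also [KP04, §1.1]. By (3),
$$\mathsf A=x_\beta(-1)x_{-\beta}(1)x_\beta(-1)=[(\lambda,a)\mapsto(a,-\lambda)]\,\Phi .$$
By (2), the product of the elements $\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$ of the three long root $\mathrm{SL}_2$'s acts, up to a constant sign, by
$$\mathsf Sf(\lambda,\mu,Z)=\iint f(\lambda,a,\xi)\,\psi\Big(\frac{a\mu+\langle\xi,Z\rangle}{\lambda}\Big)\,da\,d\xi .$$
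Hence
$$\mathsf S\mathsf Af(a,\mu,Z)=\iint(\Phi f)(\lambda,a,\xi)\,\psi\Big(\frac{-\lambda\mu+\langle\xi,Z\rangle}{a}\Big)\,d\lambda\,d\xi .$$
The element $\mathsf S\mathsf A$ normalizes the maximal torus and conjugates $\psi(t\lambda)$ to $x_\beta(t)$. It therefore conjugates $\iota$ to the action of $\mathrm{SL}_2^\beta$, and the claim follows from (3). ∎

## 3. Quadratic algebras and a commuting metaplectic group

Fix $B$ and put $K_d=F[z]/(z^2-d)$. The group $G$ acts fibrewise on
$$\mathcal K_B=\int_F^\oplus\Pi_{B\otimes K_d}\,dd .$$
We write $(\boldsymbol\lambda,\mathbf a,\boldsymbol\xi)$ for the coordinates over $K_d$. Define new coordinates over $F$ by
$$2z\boldsymbol\lambda=\lambda_0(z+y),\quad 2z\mathbf a=a_0(z+y)+\frac a{\lambda_0},\quad 2z\boldsymbol\xi=\xi_0(z+y)+\xi,\quad \lambda=d-y^2 .\tag{3.1}$$
Thus $\lambda_0,a_0,\xi_0$ are the traces of $\boldsymbol\lambda,\mathbf a,\boldsymbol\xi$. This birational substitution gives
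$$\mathcal K_B=L^2(\lambda_0,a_0,\xi_0)\otimes L^2(y)\otimes L^2(\lambda,a,\xi).$$
The first and third factors are copies of the space of $\Pi_B$.

**Proposition 3.1.** *The representation $\sigma=1\otimes\omega_{y^2}\otimes\iota$ of $\mathrm{Mp}_2(F)$ on $\mathcal K_B$ commutes with $G$ and with all Heisenberg operators with $t\in F$, $v\in J$. Moreover, $\sigma(u(t))=\psi(td)$.*

*Proof.* The last claim holds because $d=y^2+\lambda$. By (3.1), the Heisenberg operators with $t\in F$ and $v\in J$ act on the first factor only. These include $x_\beta(t)$.

*The group $M$.* The elements $1$ and $z-y$ form an orthogonal basis of $K_d$ for the quadratic form $t\mapsto\mathrm{Tr}(\boldsymbol\lambda t^2)$. The values of the form on them are $\lambda_0$ and $\lambda_0\lambda$. The corresponding coordinates of $(\mathbf a,\boldsymbol\xi)$ are $(a_0,\xi_0)$ and $(a/\lambda_0,\xi)$.

Since $M$ is perfect, its action is determined by its effect on the Heisenberg operators. It therefore acts on these two sets of variables by Weil representations with parameters $\lambda_0$ and $\lambda_0\lambda$. On the third factor this is $\Pi_B|_M$ conjugated by $[(\lambda,a)\mapsto(\lambda_0\lambda,a/\lambda_0)]$. That operator comes from the torus of $\mathrm{SL}_2^\beta$, which normalizes $M$. Hence the action of $M$ commutes with $\sigma$.

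*The operator $x_{-\beta}(t)$.* Let $L,A,\Xi$ be the three linear polynomials in $z$ on the right hand sides of (3.1). Then $\mathrm{Tr}(n(\boldsymbol\xi)/\boldsymbol\lambda\mathbf a)$ is the sum of the residues of
$$\frac{n(\Xi)\,dz}{(z^2-d)\,L\,A}$$
at $z^2=d$. The residue theorem gives
$$\mathrm{Tr}\,\frac{n(\boldsymbol\xi)}{\boldsymbol\lambda\mathbf a}=\frac{n(\xi_0)}{\lambda_0a_0}+\frac{n(\xi)}{\lambda a}-\operatorname*{Res}_{A=0}\frac{n(\Xi)\,dz}{(z^2-d)\,L\,A}.$$
The last term is unchanged by $L\mapsto L+tA$. Write $\Phi_0$ and $\Phi$ for the phase functions of the first and third factors. Then
$$x_{-\beta}(t)=(\Phi_0\Phi)^{-1}\,[L\mapsto L+tA]\,\Phi_0\Phi .$$
Put $\kappa=t/(\lambda_0(\lambda_0+ta_0))$. By (3.1), the map $L\mapsto L+tA$ fixes $d,a_0,\xi_0,a$ and sends
$$\lambda_0\mapsto\lambda_0+ta_0,\qquad y\mapsto y+\kappa a,\qquad \xi\mapsto\xi-\kappa a\,\xi_0 .$$
The map on $\lambda_0$ involves only the first factor. The other two maps are translations by multiples of $a$ at fixed $d$. Apply Lemma 2.3 and then Lemma 2.1 with $q=y^2$. These translations become multiplications by functions of $Z$, $w$ and the variables of the first factor. Such functions commute with $\sigma$. ∎

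## 4. The action of $\mathrm{PGSp}_8$

### 4.1 The long root

Write $h=\left(\begin{smallmatrix}h'&r\\r^t&h_{44}\end{smallmatrix}\right)$ and put $\Delta=\det h'$. Let $B$ be the even Clifford algebra of $h'$. Then $B_h=B\otimes K_d$ with
$$d=\det h=\Delta\,(h_{44}-r^th'^{-1}r).$$
Hence $L^2(X)=\int^\oplus L^2(r)\otimes\mathcal K_B\,dh'$. In the coordinates (3.1) define
$$\tau(g)=\omega_q(g)\otimes\iota(g^\Delta),\qquad q(r,y)=r^th'^{-1}r+y^2/\Delta .\tag{4.1}$$
The form $q$ has rank four and square determinant. So $\tau$ is a representation of $\mathrm{SL}_2(F)$ and $\chi_q=1$. We assign $\tau$ to the $\mathrm{SL}_2\subset H$ in the fourth coordinate.

**Lemma 4.1.** *The representation $\tau$ commutes with $G$ and with $\mathbf m(\mathrm{GL}_3\times1)$. On the upper triangular subgroup it agrees with the prescribed action of $Q$.*

*Proof.* By (2.2), $\tau(g)$ is the tensor product of $\sigma(g^\Delta)$ with a Weil operator in $r$. It commutes with $G$ by Proposition 3.1, and $\tau(u(t))=\psi(th_{44})$.

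A change of basis with determinant $c$ replaces $z$ by $cz$. Suppose it preserves the span of $e_1,e_2,e_3$. Then it fixes $\lambda_0,a_0,\xi_0$ and sends $(y,\lambda,a,\xi)$ to $(cy,c^2\lambda,ca,c\xi)$. For $k=\mathrm{diag}(1,1,1,c)$ we also have $r\mapsto cr$, so by (2.3) the resulting operator is $\tau(\mathrm{diag}(c^{-1},c))$. For $k\in\mathrm{GL}_3$ we have $\Delta\mapsto c^2\Delta$. The form $q$ is then preserved, and by (2.3) the operator $\iota(g^\Delta)$ is carried to $\iota(g^{c^2\Delta})$. ∎

### 4.2 The relation of type $C_2$

**Proposition 4.2.** *There is a unitary representation of $\mathrm{Sp}_4(F)$ on $L^2(X)$ whose restrictions to the two simple root $\mathrm{SL}_2$'s are $\mathbf m(1_2\times\mathrm{SL}_2)$ and $\tau$.*

*Proof.* We exhibit both actions inside a Weil representation tensored with the $L^2$-space of a quadric.

*Step 1: coordinates.* Let $h''$ be the upper left $2\times2$ block of $h$, and let $r_3,r_4$ be the columns of the upper right block. Put $i=e_1\wedge e_2$, $\delta=i^2=-\det h''$ and $D=F[i]$. Let $\chi$ be the quadratic character attached to $D$.

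Let $f_3,f_4$ be the projections of $e_3,e_4$ orthogonal to $e_1,e_2$, and let $S$ be their Gram matrix. Put $j_3=e_1f_3$ and $j_4=e_1f_4$. Then $B=D\oplus Dj_3$, and
$$\Delta=-\delta S_{33},\qquad d=-\delta\det S,\qquad zj_3=i\,(S_{34}j_3-S_{33}j_4).$$
We also put $\epsilon=h_{11}/\delta$, so that $\alpha:=j_3^2=-h_{11}S_{33}=\epsilon\Delta$.

Write $\xi\in J$ as $\bar\zeta+x^\times j_3$. Here $\zeta\in\mathrm{Herm}_3(D)$, and $x^\times$ is the skew matrix attached to $x\in D^3$. For $\xi=(\zeta,x)$ and $Z=(Y,\hat x)$ we have
$$n(\xi)=\det\zeta+\alpha\,x^*\zeta x,\qquad\langle\xi,Z\rangle=\operatorname{tr}(\zeta Y)-\alpha\,\mathrm{Tr}_{D/F}(x^*\hat x).\tag{4.2}$$
By $\mathrm{GL}_3(D)$-equivariance it suffices to check the first identity for diagonal $\zeta$, where it is immediate.

Write $\xi_0=(\zeta_0,x_0)$ in the same way. The component of $2z\boldsymbol\xi$ along $Dj_3\oplus Dj_4$ is $p_4^\times j_3-p_3^\times j_4$, where
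$$p_3=iS_{33}x_0,\qquad p_4=x+p_3\,s/S_{33},\qquad s=S_{34}+y/i\in D .$$
Let $p=(p_3,p_4)$ and $\hat S=\left(\begin{smallmatrix}S_{33}&s\\\bar s&S_{44}\end{smallmatrix}\right)$. Then $\lambda=-\delta\det\hat S$. An element $k\in\mathrm{SL}_2(F)$ acting on $e_3,e_4$ sends
$$(r_3,r_4)\mapsto(r_3,r_4)k^t,\qquad p\mapsto pk^t,\qquad \hat S\mapsto k\hat Sk^t .\tag{4.3}$$
It fixes the remaining coordinates $h'',\lambda_0,a_0,\zeta_0,a,\zeta$.

*Step 2: an equivariant Fourier transform.* We have
$$p\hat S^{-1}p^*=\frac{p_3p_3^*}{S_{33}}+\frac{S_{33}\,xx^*}{\det\hat S},\qquad \frac\alpha\lambda=\frac{\epsilon S_{33}}{\det\hat S}.$$
Hence the function
$$\hat\Phi=\psi\Big(\frac{\det\zeta}{\lambda a}+\frac{\epsilon\operatorname{tr}(\zeta\,p\hat S^{-1}p^*)}a\Big)=\Phi\cdot\psi\Big(\frac{\epsilon\,p_3^*\zeta p_3}{S_{33}\,a}\Big)$$
is invariant under (4.3). Define a unitary operator $\mathcal F$, which replaces $\zeta$ by $T\in\mathrm{Herm}_3(D)$, by
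$$\hat\Phi f=\int(\mathcal Ff)\,\psi(\epsilon\operatorname{tr}(\zeta T)/a)\,dT .$$
On $\mathcal Ff$ the element $k$ still acts by (4.3), and it fixes $T$.

*Step 3: the action of $\tau$ on $\mathcal Ff$.* Put $T'=T-p_3p_3^*/S_{33}$. The operator $\mathcal F$ is the $\zeta$-part of the transform in Lemma 2.3, with dual variable $Y=-\epsilon T'$. Consider the quadratic form
$$q'(x)=-\alpha\,x^*Y^{-1}x=\Delta\,x^*T'^{-1}x,$$
and put $w=-Y\hat x$. By (4.2),
$$-\langle\xi,Z\rangle=-\operatorname{tr}(\zeta Y)+(x,w),\qquad n(Z)=\det Y-q'(w).$$
Since $\chi_{q'}=\chi$, Lemmas 2.3 and 2.1 show that $\chi(a)\,\iota\,\chi(a)=\omega_{q'}\otimes\rho_{\det Y}$.

The form in (4.1) equals $r_4^th''^{-1}r_4+s\bar s/S_{33}$. Introduce the Hermitian $4\times4$ matrix $W$ and the quadratic form $q_W$ given by
$$W=\begin{pmatrix}S_{33}&p_3^*\\p_3&T\end{pmatrix},\qquad q_W(s,p_4)=\begin{pmatrix}s\\p_4\end{pmatrix}^{\!*}W^{-1}\begin{pmatrix}s\\p_4\end{pmatrix}.$$
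Taking the Schur complement of $S_{33}$ gives $q_W=s\bar s/S_{33}+x^*T'^{-1}x$ and $\Delta\det Y=\delta\epsilon^3\det W$. By (2.2) we conclude that
$$\chi(a)\,\tau\,\chi(a)=\omega_{h''^{-1}}\otimes\omega_{q_W}\otimes\rho_{\delta\epsilon^3\det W}.\tag{4.4}$$
The three factors act in $r_4$, in $(s,p_4)$ and in $(m,a)$ respectively, where $m=S_{44}-q_W(s,p_4)$.

*Step 4: a representation of $\mathrm{Sp}_4$.* Fix $h'',\lambda_0,a_0,\zeta_0,T$ and put $c=\delta\epsilon^3\det T$. Consider the quadric
$$\mathcal Q=\{(a,R,a^\flat)\in F\times\mathrm{Herm}_2(D)\times F:\ aa^\flat-\det R=c\},$$
where $R$ is indexed by $3,4$. The group $\mathrm{Sp}_4(F)$ acts on $\mathcal Q$ through the sum of its five-dimensional and its trivial representation. The element $\mathbf m(k)$ with $k\in\mathrm{SL}_2(F)$ acts by $R\mapsto k^{-t}Rk^{-1}$. The long root $\mathrm{SL}_2$ fixes $R_{34}$ and acts linearly on the columns $(R_{44},a)$ and $(a^\flat,R_{33})$. In particular, $\bar u(t)$ sends
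$$\frac{R_{33}}a\ \mapsto\ \frac{R_{33}}a+\frac{t\,(c-R_{34}\bar R_{34})}{a(a+tR_{44})}.$$

Use $(a,R)$ as coordinates on $\mathcal Q$ and apply the Fourier transform with kernel $\psi(\operatorname{tr}(S^0R)/a)$, where $S^0\in\mathrm{Herm}_2(D)$. After the transform in $R_{33}$, comparison with (2.1) shows that the long root $\mathrm{SL}_2$ acts on $(R_{44},a)$ by $\rho_e$ with $e=S^0_{33}(c-R_{34}\bar R_{34})$. Now apply Lemma 2.1 with $q^0(S_{34}^0)=S^0_{34}\bar S^0_{34}/S^0_{33}$ and $w=S^0_{33}R_{34}$. After the full transform and conjugation by $\chi(a)$, the action is $\omega_{q^0}\otimes\rho_{cS^0_{33}}$.

Tensor $L^2(\mathcal Q)$ with the Weil representation of $\mathrm{Sp}_4(F)$ attached to the quadratic space $(F^2,h''^{-1})\perp(D^3,T^{-1})$, in the variables $(r_3,r_4,p_3,p_4)$. Put $\hat S=S^0+p^*T^{-1}p$. Then $\mathbf m(k)$ acts by (4.3). Taking the Schur complement of $T$ in $W$ gives
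$$q_W(s,p_4)=p_4^*T^{-1}p_4+q^0(S^0_{34}),\qquad cS^0_{33}=\delta\epsilon^3\det W,\qquad S^0_{44}-q^0(S_{34}^0)=m .$$
So the long root $\mathrm{SL}_2$ acts by (4.4). Integrating over the fixed variables proves the proposition. ∎

### 4.3 Proof of Theorem A

We check the Curtis–Tits relations for $H$. Three of the simple root $\mathrm{SL}_2$'s lie in $\mathbf m(\mathrm{SL}_4)$, and the fourth acts by $\tau$. By Lemma 4.1, $\tau$ commutes with the first two. By Proposition 4.2, it generates a representation of $\mathrm{Sp}_4(F)$ with the third.

We obtain a unitary representation of $H$. It commutes with $G$ because its generators do. The group $Q$ is generated by $\mathbf m(\mathrm{SL}_4)$ and the upper triangular subgroup of the fourth $\mathrm{SL}_2$. By Lemma 4.1, it acts as prescribed.

Let the similitude $\mathrm{diag}(1_4,c1_4)$ act by $h\mapsto ch$, together with the isomorphism $B_{ch}\to B_h$ given by $e_ie_j\mapsto ce_ie_j$. This operator commutes with $G$ and with $\mathbf m(\mathrm{GL}_4)$. It sends $r\mapsto cr$, $z\mapsto c^2z$ and $\Delta\mapsto c^3\Delta$. By (2.2) and (2.3) it conjugates $\tau(g)$ to $\tau(g^c)$. Thus $\mathrm{GSp}_8(F)$ acts. Its central element $\mathbf m(c^{-1})\,\mathrm{diag}(1_4,c^21_4)$ acts trivially on $X$, which completes the proof. ∎

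## 5. The Lie algebra action and infinitesimal characters

Let $F=\mathbb R$. All Lie algebras in this section are complexified. For $F=\mathbb C$, the same arguments apply separately to the holomorphic and the antiholomorphic parts.

### 5.1 Differential operators

The trace zero part of $B_h$ is $\Lambda^2F^4$. Hence $\mathrm{Herm}_3(B_h)=\mathrm{Sym}_3(K_h)\oplus(\Lambda^2F^4)^3$. Let $\boldsymbol\eta\in K_h^7$ consist of $\mathbf a$ and the first component of $\boldsymbol\xi$, and let $\mathbf x$ be the second component. Define coordinates $(h,\lambda_0,\ell,\eta_0,\eta,v)$ on $X$ by
$$2z\boldsymbol\lambda=\lambda_0z+\ell,\qquad 2z\boldsymbol\eta=\eta_0z+\ell\eta,\qquad 2z\mathbf x=v\in(\Lambda^2F^4)^3 .$$
Let $\mathcal D$ be the algebra of differential operators whose coefficients are polynomial in $(\eta_0,\eta,v)$, rational in $(h,\lambda_0,\ell)$, and have no pole along $\lambda_0=0$. It is a localization of a Weyl algebra, so it is simple.

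**Lemma 5.1.** *The derived representation is given by a homomorphism $d\Omega:U(\mathfrak g\oplus\mathfrak h)\to\mathcal D$.*

*Proof.* By Theorem 2.2, generators of $\mathfrak g$ act by elements of $\mathcal D$. So does the Lie algebra $\mathfrak q$ of $Q$. By (4.1), the generator of $\tau(\bar u(t))$ is a differential operator of the required form, except for a possible pole along $\lambda_0=\mathrm{Tr}\,\boldsymbol\lambda=0$.

This operator commutes with the element $\mathsf A\in G$ from Lemma 2.3. The element $\mathsf A$ exchanges the divisors $\mathrm{Tr}\,\boldsymbol\lambda=0$ and $\mathrm{Tr}\,\mathbf a=0$, and its phase is regular at their generic points. The operator has no pole along the second divisor, so it has none along the first.

These formulas hold for smooth vectors, in the sense of distributions on a dense open set. A differential operator that kills all smooth vectors is zero, since they are dense in $L^2(X)$. Hence we obtain a homomorphism. ∎

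### 5.2 Reduction along the Heisenberg radical

The Lie algebra $\mathfrak n$ acts by the operators $\lambda_0$, $\eta_0$ and $\partial_\eta+\lambda_0\partial_{\eta_0}$. Let $\mathcal B\subset\mathcal D$ be the subalgebra of operators in $(h,\ell,v)$ alone. Then
$$\mathcal N:=\mathcal D/\mathcal D\mathfrak n=\mathbb C[\partial_{\lambda_0},\partial_{\eta_0},\eta]\otimes\mathcal B$$
is a $(\mathcal D,\mathcal B)$-bimodule. The action of $\mathfrak n$ on $\mathcal N$ is locally nilpotent, and $\mathcal N^{\mathfrak n}=\mathcal B$. An operator in $\mathcal D$ that preserves $\mathcal N^{\mathfrak n}$ acts on it by left multiplication with an element of $\mathcal B$. This defines a homomorphism $\operatorname{res}$.

Let $\mathfrak l=\mathfrak m\oplus\mathbb CH_0$ be the Levi subalgebra, where $H_0$ is the coroot of the highest root. We compute $\operatorname{res}$ on $\mathfrak l$ and on $\mathfrak q$. The result is expressed through the following commuting actions, all denoted $\varpi$, on functions of $(\ell,v)$:

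- $M$ acts by the Weil representation attached to the form $-2\,\mathrm{Pf}/\ell$ on $\Lambda^2F^4$;
- $\exp(tH_0)$ acts by $[(\ell,v)\mapsto(e^{-2t}\ell,e^{-t}v)]$;
- $k\in\mathrm{GL}_4$ acts by $[(\ell,v)\mapsto\det k\cdot(\ell,\Lambda^2(k^{-t})v)]$.

By Theorem 2.2(2), $M$ acts separately on $\boldsymbol\eta$ and on $\mathbf x$. The reduction of its action on $\boldsymbol\eta$ is by functions of $(h,\ell)$. It is thus a character of $\mathfrak m$, hence zero. On $\mathbf x$ it acts by the Weil representation of the form $-\mathrm{Tr}(\mathbf x^2/\boldsymbol\lambda)$, which equals $-2\,\mathrm{Pf}(v)/\ell$ at $\lambda_0=0$. So $\operatorname{res}\circ\, d\Omega=d\varpi$ on $\mathfrak m$. By (2.3),
$$d\Omega(H_0)=2(\lambda_0\partial_{\lambda_0}+\tfrac12)+\textstyle\sum(\eta_0\partial_{\eta_0}+\tfrac12)-\sum(\eta\partial_\eta+\tfrac12)+d\varpi(H_0).$$
Each sum has seven terms, so $\operatorname{res}d\Omega(H_0)=d\varpi(H_0)-8$. The number $8$ is the value on $H_0$ of half the sum of the roots in $\mathfrak n$. Therefore
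$$\operatorname{res}d\Omega(\mathsf z)=d\varpi(\mathsf z^{\mathfrak l})\qquad(\mathsf z\in Z(\mathfrak g)),\tag{5.1}$$
where $\mathsf z^{\mathfrak l}\in Z(\mathfrak l)$ has the same Harish-Chandra image as $\mathsf z$.

The element $\mathbf m(k)$ fixes $\lambda_0,\eta_0,\eta$. It acts on the other variables by $[h\mapsto khk^t]\otimes\varpi(k)$.

The moment maps of the dual pair $(\mathrm{Sp}_6,\mathrm O_6)$ are both dominant. Hence $d\varpi$ is injective on $U(\mathfrak l)$ and on $U(\mathfrak{gl}_4)$, and the symbols of the operators $d\varpi(E_{ij})$ are algebraically independent.

**Lemma 5.2.** *If $T\in\mathcal D$ commutes with $\mathfrak g$ and $\operatorname{res}T=0$, then $T=0$.*

*Proof.* Grade $U(\mathfrak n)$ and $U(\bar{\mathfrak n})$ by $H_0$. Let $\mathcal N_j\subset\mathcal N$ be the subspace killed by all elements of $U(\mathfrak n)$ of degree greater than $j$. We have maps of right $\mathcal B$-modules
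$$U(\bar{\mathfrak n})_{-j}\otimes\mathcal B\to\mathcal N_j/\mathcal N_{j-1}\hookrightarrow\mathrm{Hom}(U(\mathfrak n)_j,\mathcal B).$$
The composite is given by the Shapovalov matrix, a square matrix with entries in $U(\mathfrak l)\subset\mathcal B$. This matrix is invertible over the skew field of fractions of $U(\mathfrak l)$, because generalized Verma modules are simple for generic parameters.

By induction on $j$, the quotient $\mathcal N/U(\bar{\mathfrak n})\mathcal B$ is a torsion $\mathcal B$-module. The operator $T$ kills $U(\bar{\mathfrak n})\mathcal B$, and $\mathcal N$ is free over the domain $\mathcal B$. Hence $T\mathcal N=0$. Since $\mathcal D$ is simple, $T=0$. ∎

### 5.3 The reduction is an induced representation

Let $I$ be the representation of $H$ obtained from $\varpi|_{\mathrm{GL}_4}$ by normalized induction from the Siegel parabolic subgroup opposite to $Q$. In the non-compact picture, $\left(\begin{smallmatrix}A&B\\C&D\end{smallmatrix}\right)$ acts on functions of $b\in\mathrm{Sym}_4(F)$ by
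$$[b\mapsto(Ab+B)(Cb+D)^{-1}]\;\varpi(Cb+D).$$
After the Fourier transform with kernel $\psi(\operatorname{tr}hb)$, its derivative is a homomorphism $dI:\mathfrak h\to\mathcal B$.

**Proposition 5.3.** *On $\mathfrak h$ we have $\operatorname{res}\circ\,d\Omega=dI$.*

*Proof.* The two homomorphisms agree on $\mathfrak q$, and both commute with $d\varpi(\mathfrak l)$. Let $\Gamma(C)$, for $C\in\mathrm{Sym}_4$, be their difference on the opposite nilradical. The linear map $\Gamma$ is $\mathrm{GL}_4$-equivariant. Its values commute with the entries of $h$, because the brackets of the two nilradicals lie in $\mathfrak{gl}_4$. It suffices to show that $\gamma=\Gamma(E_{44})$ vanishes.

Write $v=v'+v''\wedge e_4$ with $v'\in(\Lambda^2F^3)^3$ and $v''\in(F^3)^3$. We claim that under both homomorphisms the fourth $\mathfrak{sl}_2$

- (a) commutes with $v''$ and with $\ell\partial_{v'}$;
- (b) normalizes the span of $\ell$ and $\ell\partial_{h_{44}}$.

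For $I$, the matrix $Cb+D$ differs from the identity only in its last row. Such matrices commute with $v''$ and $\ell\partial_{v'}$ under $\varpi$, which gives (a). The column $(\ell b_{44},\ell)$ transforms linearly, which gives (b).

For $\Omega$, the operators in (a) are reductions of Heisenberg operators, up to linear maps depending only on $h'$. These commute with $\tau$ by Proposition 3.1. Further, $\tau$ normalizes the span of $\lambda_0y=\ell$ and $\lambda_0\partial_y$ in the coordinates (3.1). Since $d=\lambda+y^2$, the reduction of $\lambda_0\partial_y$ is $2\ell\partial_d=2\Delta^{-1}\ell\partial_{h_{44}}$. This gives (b).

A two-dimensional $\mathfrak{sl}_2$-module is determined by the action of the Borel subalgebra. Hence $\gamma$ commutes with $h$, $\ell$, $\ell\partial_{h_{44}}$, $v''$ and $\ell\partial_{v'}$. It follows that $\gamma$ is a polynomial in $v''$ and $\ell\partial_{v'}$ whose coefficients are functions of $(h',r,\ell)$.

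By equivariance we may evaluate at $h'=1$, $r=0$. Equivariance under $\mathrm{diag}(1,1,1,c)$ then shows that $\gamma=\ell^{-2}P(v'',\ell\partial_{v'})$ for a polynomial $P$. Commutation with $H_0$ shows that $P$ is quartic.

The arguments of $P$ form three vectors in the standard representation of $\mathfrak m=\mathfrak{sp}_6$. Their invariants are generated by the three symplectic pairings. Up to constants, these are $\ell\,d\varpi(E_{4i})$ for $i\le3$. Invariance under $\mathrm{SO}_3$ now gives
$$\gamma|_{h=1}=c_0\sum_{i\le3}d\varpi(E_{4i})^2$$
for a constant $c_0$.

Let $E$ be the matrix of symbols of the $d\varpi(E_{ij})$. By $\mathrm{SO}_4$-equivariance, for each unit vector $e$ the symbol of $\Gamma(ee^t)|_{h=1}$ is
$$c_0\big(|E^te|^2-(e^tEe)^2\big).$$
Since $\Gamma$ is linear, this must be the restriction of a quadratic form in $e$ to the unit sphere. For generic $E$, the function $(e^tEe)^2$ is not of that form. Hence $c_0=0$, and $\Gamma=0$ by equivariance. ∎

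### 5.4 Proof of Theorem B and Corollary C

By Proposition 5.3, for $\mathsf z'\in Z(\mathfrak h)$ the operator $\operatorname{res}d\Omega(\mathsf z')$ is the image under $d\varpi$ of the element of $Z(\mathfrak{gl}_4)$ with the same Harish-Chandra image.

For the dual pair $(\mathrm{Sp}_6,\mathrm O_6)$, an element of $Z(\mathfrak{sp}_6)$ acts in the Weil representation as the element of $Z(\mathfrak{so}_6)$ with the same Harish-Chandra image [Prz96]. Moreover, the identity matrix of $\mathfrak{gl}_4$ acts in $\varpi$ as $-2H_0$. Let $\nu_1$ be the coordinate given by $H_0$, and let $\nu_2,\nu_3,\nu_4$ be the coordinates for $\mathfrak{sp}_6$. Up to sign changes of the $\nu_i$, the parameter $\nu$ of $\mathfrak l$ then corresponds to the following parameter of $\mathfrak{gl}_4$:
$$\frac12\begin{pmatrix}1&1&1&1\\1&1&-1&-1\\1&-1&1&-1\\1&-1&-1&1\end{pmatrix}\nu .$$
This matrix preserves the root system of $F_4$, so it lies in $W(F_4)$. Together with (5.1), this gives
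$$\operatorname{res}\big(d\Omega(\mathsf z)-d\Omega(\mathsf z^H)\big)=0\qquad(\mathsf z\in Z(\mathfrak g)).$$
The operator in parentheses commutes with $\mathfrak g$, so it vanishes by Lemma 5.2.

The same formulas show that $d\Omega$ is injective on $Z(\mathfrak g)$ and on $Z(\mathfrak h)$. Every non-zero two-sided ideal in the enveloping algebra of a semisimple Lie algebra meets the center non-trivially [Dix96, 4.2.2]. This proves Theorem B. ∎

For Corollary C, note that $\Omega|_{G\times Q}$ is by construction a finite sum, over the isometry classes of $h$, of representations induced from $\Pi_{B_h}\otimes\psi(\operatorname{tr}bh)$. Mackey's imprimitivity equivalence is compatible with direct integrals, which gives the first claim.

The identities of Theorem B pass to almost every irreducible constituent of $\Omega$. Each infinitesimal character of $\mathfrak g$ corresponds to at most $[W(F_4):W(C_4)]=3$ infinitesimal characters of $\mathfrak h$. Finally, only finitely many irreducible representations share a given infinitesimal character. ∎
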